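# Sums of Squares Need Semidefinite Programming, Nonnegative Polynomials Do Not

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether semidefinite programming can be avoided for high-degree polynomials in a fixed number of variables. For sums of squares it cannot. Every compact spectrahedron is affinely isomorphic to the set of Gram matrices of a polynomial in two variables. Consequently, deciding whether a bivariate polynomial is a sum of squares is polynomial-time equivalent to general semidefinite feasibility. For the cones of nonnegative polynomials, which sums of squares only approximate, it can. We solve conic programs of dimension $N$ over these cones to high accuracy in $N^{2.372}$ arithmetic operations, or $N^{2.3+o(1)}$ using the recent bound $\omega\le 9/4$ on the matrix multiplication exponent, up to polylogarithmic factors. This is faster than the known algorithms for their sum-of-squares relaxations.

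## 1. Introduction

We study two cones of polynomials when the number of variables is fixed and the degree is large. Many problems in approximation theory, filter design, statistics and discrete geometry have the form

$$\text{minimize } c^Tx\quad\text{subject to}\quad Ax=b,\quad x\in\mathcal K,\tag{1.1}$$

where $\mathcal K$ is a product of cones of nonnegative polynomials. The usual approach replaces nonnegativity by a sum-of-squares (SOS) condition and solves a semidefinite program (SDP).

Papp and Yıldız [PY] showed that this SDP need not be formed: their interior-point method works with the SOS cone directly. Their work suggests two questions. Is the SOS cone in few variables intrinsically simpler than general semidefinite programming? And is the SOS relaxation needed at all to solve (1.1) efficiently? We show that the answer to both is no.

### 1.1. Basic definitions and notation

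Let $\mathcal V_{n,r}$ be the space of real $n$-variate polynomials of total degree at most $r$. Let $\mathcal P^{\mathcal S}_{n,r}$ be the cone of those that are nonnegative on $\mathcal S\subset\mathbb R^n$.

A *Gram matrix* of $f$ is a matrix $G\succeq0$ with $f=p^TGp$, where $p$ is the vector of monomials up to a sufficient degree. Equivalently, $G=\sum_l g_lg_l^T$, where the $g_l$ are the coefficient vectors in a decomposition $f=\sum_l g_l^2$. The Gram matrices form a compact spectrahedron $\operatorname{Gram}(f)$, which is nonempty exactly when $f$ is SOS.

*Semidefinite feasibility* is the problem of deciding, for rational symmetric matrices $S_0,\dots,S_m$, whether

$$S(y)=S_0+y_1S_1+\dots+y_mS_m\succeq0$$

for some real $y$. Polynomial time refers to the Turing model, with polynomials listed densely. *Operation counts* refer to unit-cost real arithmetic with comparisons, elementary functions and random sampling.

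We write $\omega(a)$ for the exponent of multiplying an $N\times N^a$ matrix by an $N^a\times N$ matrix, and $\omega=\omega(1)$. The function $\omega(a)$ is convex [LR]. The bracket $[\,\cdot\,]$ equals 1 if the enclosed statement holds and 0 otherwise.

### 1.2. Complexity of the two cones

For fixed $n$, nonnegativity of a polynomial is decidable in polynomial time [Ren]. No such algorithm is known for the SOS property, which is a special case of semidefinite feasibility. The complexity of the latter is a long-standing open problem [Ram, PK]. It is at least as hard as PosSLP, the problem of deciding the sign of an integer given by an arithmetic circuit [TV, ABKM].

The approximate version of SOS membership is solvable in polynomial time [GMV]. We have not found a completeness result for the exact version, even with an unbounded number of variables. Three related obstructions are known:

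- The SOS cone has no exact lift with small semidefinite blocks [Ave].
- A rational SOS polynomial may have no rational Gram matrix [Sch].
- SOS proofs from systems of constraints may need huge coefficients [OD, RW].

See [CPSV] for a survey of Gram spectrahedra.

For approximate optimization over an SOS cone of dimension $N$ with $n$ fixed, the method of [PY] takes about $N^{3.5}$ operations, or $N^{\omega+1/2}$ with fast matrix multiplication. The method of Jiang, Natura and Weinstein [JNW] is faster when $n$ is large, but has the same exponent for fixed $n$. For the cones $\mathcal P^{\mathcal S}_{n,r}$ themselves, cutting-plane methods take about $N^3$ operations in addition to the cost of separation [JLSW].

### 1.3. Contributions and outline of the paper

Our first result is a universality theorem.

**Theorem 1.1.** *Let $S_0,\dots,S_m$ be real symmetric $k\times k$ matrices. There is a polynomial $f$ in two variables, of degree $O((k+m)^6)$, and an injective affine map that takes*

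$$\{y\in[-1,1]^m : S(y)\succeq0\}$$

*onto $\operatorname{Gram}(f)$. If the matrices are rational, then $f$ and the map are rational and computable in polynomial time.*

**Theorem 1.2.** *For every fixed $n\ge2$, deciding whether a rational $n$-variate polynomial is SOS is equivalent to semidefinite feasibility under polynomial-time many-one reductions.*

The threshold is sharp, because for $n=1$ the SOS property is the same as nonnegativity. From two variables on, the SOS test is harder than the nonnegativity test that it relaxes, unless semidefinite feasibility is in P. We also show that rational SOS certificates of bivariate polynomials can have superpolynomial size (Corollary 3.1).

Our second result is an algorithm for the unrelaxed problem. Define

$$\omega_*=\min_{0\le a\le1}\max\Big\{\omega,\ \omega(a)+\tfrac{1-a}2,\ \tfrac32+a,\ \tfrac12+a\omega\Big\}.$$

The bounds $\omega<2.372$ [ADV+] and $\omega(0.7)<2.16$ [LGU] give $\omega_*\le\max\{\omega,2.31\}$. The recent preprint bound $\omega\le9/4$ [OAI] gives $\omega_*\le2.3$, by taking $a=4/5$ and using $\omega(a)\le2+a(\omega-2)$.

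**Theorem 1.3.** *Let $\mathcal K=\mathcal P^{\mathcal S_1}_{n,r}\times\dots\times\mathcal P^{\mathcal S_J}_{n,r}\subset\mathbb R^N$, with polynomials written in the basis of products of Chebyshev polynomials. Suppose that:*

- *each $\mathcal S_j$ is cut out of $[-1,1]^n$ by at most $m\ge1$ polynomial inequalities of degree at most $d_0\ge1$;*
- *$A$ has at most $N$ rows;*
- *a given $R\ge2$ bounds the absolute values of the entries of $A$, $b$, $c$ and of some optimal solution of (1.1).*

*For $0<\varepsilon<1/2$, a randomized algorithm returns, with probability at least $1-\varepsilon$, a point $\hat x\in\mathcal K$ with*

$$\|A\hat x-b\|_\infty\le\varepsilon,\qquad c^T\hat x\le\mathrm{OPT}+\varepsilon,$$

*in $N^{\omega_*+o(1)}\big(n\,m\,d_0\log(NR/\varepsilon)\big)^{O(n)}$ operations.*

The returned polynomials are exactly nonnegative. Up to $\varepsilon$, their objective value is at least as good as that of every level of every SOS hierarchy. The matrix $A$ may be dense, so the problem contains the solution of dense linear systems, whose best known exponent is $\omega$.

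Section 2 proves Theorem 1.1, and Section 3 derives its consequences. Section 4 describes nonnegativity by local conditions of small dimension. Section 5 gives an interior-point method for such conditions, and Section 6 completes the proof of Theorem 1.3.

## 2. Gram Spectrahedra of Bivariate Polynomials

We first encode a matrix inequality in a biquadratic form. We then move that form into the plane without changing its Gram matrices. A *biquadratic form* $B(u,v)$ is homogeneous of degree two in each of $u$ and $v$. Every SOS decomposition of it consists of bilinear forms.

### 2.1. From matrix inequalities to biquadratic forms

Let $A_0,\dots,A_m\in\mathbb R^{k\times k}$ and $A(y)=A_0+\sum_jy_jA_j$. Introduce variables $u=(u_0,\bar u)$, where $\bar u=(u',u'')\in\mathbb R^k\times\mathbb R^m$, and likewise $v$. Define

$$q_j=u'^TA_jv'+u_j''v_j''\qquad(j=1,\dots,m),$$

$$B=\sum_{j=1}^m q_j^2+m\,u_0^2v_0^2+v_0^2\|\bar u\|^2+u_0^2\|\bar v\|^2+2u_0v_0\,u'^TA_0v'.$$

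**Proposition 2.1.** *$\operatorname{Gram}(B)$ is the image of $\{y\in[-1,1]^m:\|A(y)\|_2\le1\}$ under an injective affine map.*

*Proof.* Let $\beta$ be a bilinear form in an SOS decomposition of $B$, and let $\bar\beta$ be its restriction to $u_0=v_0=0$. Then $\bar\beta$ vanishes at every real common zero of the $q_j$.

Testing pairs of coordinate vectors shows that

$$\bar\beta=u'^TCv'+\sum_j\alpha_ju_j''v_j''$$

for some $C$ and $\alpha$. For each $(a,b)$, the point

$$u'=e_a,\quad u''=\mathbf 1,\quad v'=e_b,\quad v_j''=-(A_j)_{ab}$$

is also a common zero. Hence $C=\sum_j\alpha_jA_j$, that is, $\bar\beta=\sum_j\alpha_jq_j$.

The Gram matrices of $B$ can therefore be written in the linearly independent system

$$u_0v_0;\qquad q_1,\dots,q_m;\qquad v_0\bar u;\qquad u_0\bar v.$$

We compare terms according to their degrees in $(u_0,v_0)$.

- Degrees $(2,2)$, $(2,0)$ and $(0,2)$ force the first, fourth and third diagonal blocks to be $m$, $I$ and $I$. Degrees $(2,1)$ and $(1,2)$ force the corresponding off-diagonal blocks to vanish.
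- In degree $(0,0)$, set $u'=0$. The products $u_j''v_j''u_l''v_l''$ with $j\le l$ are independent, so the second diagonal block is $I$.
- Degree $(1,0)$ gives $\sum_j\ell_j(\bar v)q_j=0$ for certain linear forms $\ell_j$. The coefficient of $u_j''$ is $\ell_jv_j''$, so every $\ell_j$ is zero. Degree $(0,1)$ is symmetric.
- In degree $(1,1)$, let $-y_j$ be the entry indexed by $(u_0v_0,q_j)$, and let $Y$ be the block indexed by $(v_0\bar u,u_0\bar v)$. Then $\bar u^TY\bar v=u'^TA_0v'+\sum_jy_jq_j$, so $Y=A(y)\oplus\operatorname{diag}(y)$.

Thus the symmetric matrices that represent $B$ in this system are exactly

$$\begin{pmatrix}m&-y^T\\-y&I\end{pmatrix}\oplus\begin{pmatrix}I&Y\\Y^T&I\end{pmatrix},\qquad y\in\mathbb R^m.$$

The second block is positive semidefinite exactly when $\|A(y)\|_2\le1$ and $\|y\|_\infty\le1$. In that case $\|y\|_2^2\le m$, so the first block is positive semidefinite as well. ∎

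### 2.2. From biquadratic forms to two variables

Substituting monomials in two variables for $u$ and $v$ does not suffice, since a decomposition could then use other lattice points of the Newton polygon. We remove these by imposing Newton polygon conditions, in the sense of Reznick [Rez], at many real points simultaneously. The rounding of affine functions used below also appears in the theory of polyhedral divisors [AH].

**Proposition 2.2.** *For every biquadratic form $B$ in $\kappa+\kappa$ variables there is a polynomial $f\in\mathbb R[s,z]$ of degree $O(\kappa^6)$ such that $\operatorname{Gram}(f)$ is the image of $\operatorname{Gram}(B)$ under an injective linear map. For rational $B$, both $f$ and the map are rational and computable in polynomial time.*

*Proof.* **Construction.** Index the coordinates of $u$ and of $v$ by

$$\mathcal A=\{j+2\kappa j^2:0\le j<\kappa\}.$$

A sum of two elements of $\mathcal A$ determines $j+j'$ and $j^2+j'^2$, and hence its two summands. Let $Q=2\max\mathcal A+1$. Write each integer $0\le i<Q^2$ as $i=a+Qb$ with $0\le a,b<Q$.

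For every $e\in\{0,\dots,Q-1\}\setminus\mathcal A$, take the following two pairs $(\lambda,\lambda')$ of affine functions of $i$.

| $\lambda(i)$ | $\lambda'(i)$ | $\lfloor\lambda(i)\rfloor$ | $\lfloor\lambda'(i)\rfloor$ |
|---|---|---|---|
| $(i-e)/Q$ | $(i-e-1)/Q$ | $b-[a<e]$ | $b-[a\le e]$ |
| $(i-eQ)/Q^2$ | $(i-(e+1)Q)/Q^2$ | $-[b<e]$ | $-[b\le e]$ |

Number all these pairs by $\tau=1,2,\dots$. Each difference $\lfloor\lambda_\tau(i)\rfloor-\lfloor\lambda'_\tau(i)\rfloor$ is nonnegative, and

$$\sum_\tau\big(\lfloor\lambda_\tau(i)\rfloor-\lfloor\lambda'_\tau(i)\rfloor\big)=[a\notin\mathcal A]+[b\notin\mathcal A].\tag{2.1}$$

For $a,b\in\mathcal A$ and $i=a+Qb$, define

$$w_i=z^i\prod_\tau\Big(\frac{s-\tau}{s+\tau}\Big)^{\lfloor\lambda_\tau(i)\rfloor}.$$

Every exponent is the sum of a function of $a$ and a function of $b$. Therefore $w_i=\xi_a\zeta_b$ for suitable $\xi_a,\zeta_b\in\mathbb Q(s)[z]$. Put

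$$h=\prod_\tau(s^2-\tau^2)^Q,\qquad f=h^2\,B(\xi,\zeta).$$

Each $hw_i$ is a polynomial of degree $O(Q^2)=O(\kappa^6)$ whose integer coefficients have polynomial bit size. The polynomial $f$ is a linear combination of their pairwise products.

The substitution sends $u_au_{a'}v_bv_{b'}$ to a term of $z$-degree $(a+a')+Q(b+b')$. Since $a+a'<Q$, this degree determines $\{a,a'\}$ and $\{b,b'\}$. So the substitution is injective on biquadratic forms, and also on bilinear forms.

It remains to prove that if $f=\sum_lG_l^2$, then every $g_l=G_l/h$ lies in the real span of the $w_i$. The SOS decompositions of $f$ and of $B$ then correspond term by term.

**Valuations.** For $P\in\mathbb R\cup\{\infty\}$, $\sigma\in\mathbb R$ and $g=\sum_ig^{(i)}(s)z^i\in\mathbb R(s)[z]$, let

$$\operatorname{val}(g)=\min_i\big(\operatorname{ord}_P g^{(i)}-\sigma i\big).$$

Expand in $z$ and a real local parameter at $P$. The parts of least weight are real Laurent polynomials, and their squares cannot cancel. Thus

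$$\operatorname{val}\Big(\sum_lg_l^2\Big)=2\min_l\operatorname{val}(g_l).$$

On the other hand, $\sum_lg_l^2$ is a linear combination of the products $w_iw_{i'}$. Consequently,

$$\operatorname{val}(g_l)\ge\min_i\operatorname{val}(w_i).\tag{2.2}$$

Fix $g=g_l$. Comparing degrees in $z$ shows that $g^{(i)}=0$ for $i\ge Q^2$. We apply (2.2) in three ways.

1. Take $P=\tau$ and let $\sigma$ be the slope of $\lambda_\tau$. Every $w_i$ has valuation greater than $\lambda_\tau(0)-1$. Hence $\operatorname{ord}_\tau g^{(i)}>\lambda_\tau(i)-1$, that is, $\operatorname{ord}_\tau g^{(i)}\ge\lfloor\lambda_\tau(i)\rfloor$.
2. Take $P=-\tau$ and let $\sigma$ be the slope of $-\lambda'_\tau$. For $a,b\in\mathcal A$ we have $\lfloor\lambda_\tau(i)\rfloor=\lfloor\lambda'_\tau(i)\rfloor$, so every $w_i$ has valuation at least $-\lambda'_\tau(0)$. Hence $\operatorname{ord}_{-\tau}g^{(i)}\ge-\lambda'_\tau(i)$, that is, $\operatorname{ord}_{-\tau}g^{(i)}\ge-\lfloor\lambda'_\tau(i)\rfloor$.
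3. Take $P=\infty$ and $\sigma=0$. This gives $\operatorname{ord}_\infty g^{(i)}\ge0$.

The function $g^{(i)}$ has no other poles, because $hg^{(i)}$ is a polynomial. The orders of a nonzero rational function on the complex projective line sum to zero.

By (2.1), $g^{(i)}=0$ unless $a,b\in\mathcal A$. If $a,b\in\mathcal A$ and $g^{(i)}\ne0$, then all the bounds above are equalities and $g^{(i)}$ has no further zeros. So $g^{(i)}z^i$ is a constant multiple of $w_i$. ∎

*Proof of Theorem 1.1.* Multiply the $S_j$ by a positive rational number so that $\sum_{j\ge0}\|S_j\|_2\le2$, and let $A(y)=I-S(y)$. On $[-1,1]^m$, the condition $\|A(y)\|_2\le1$ is equivalent to $S(y)\succeq0$. Apply Propositions 2.1 and 2.2 with $\kappa=1+k+m$. ∎

## 3. The Complexity of Recognizing Sums of Squares

We use the following bound of Porkolab and Khachiyan [PK]. If a rational inequality $S(y)\succeq0$ is feasible, then it has a solution with $\|y\|_\infty\le2^{2^\ell}$, where $\ell$ is a fixed polynomial in the input length.

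*Proof of Theorem 1.2.* Nonemptiness of $\operatorname{Gram}(f)$ is a semidefinite feasibility problem of polynomial size.

For the converse, put $t_0=1/2$ and consider the following system in $y'\in[-1,1]^m$ and $t_1,\dots,t_\ell\in[-1,1]$:

$$t_\ell S_0+\sum_jy_j'S_j\succeq0,\qquad X_j:=\begin{pmatrix}1&t_j\\t_j&t_{j+1}\end{pmatrix}\succeq0\quad(0\le j<\ell).$$

Any solution has $t_\ell>0$, and then $S(y'/t_\ell)\succeq0$. Conversely, a solution $y$ of $S(y)\succeq0$ with $\|y\|_\infty\le2^{2^\ell}$ gives the solution $t_j=2^{-2^j}$, $y'=t_\ell y$.

Theorem 1.1 turns this system into a bivariate polynomial that is SOS exactly when $S(y)\succeq0$ is feasible. Adding unused variables does not change the SOS property. ∎

In particular, recognizing bivariate sums of squares is PosSLP-hard [TV]. Theorem 1.1 also limits the methods that round numerical solutions to exact rational certificates.

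**Corollary 3.1.** *There are polynomials $f_\ell\in\mathbb Q[s,z]$ of encoding length $\ell^{O(1)}$ that are sums of squares of rational polynomials, but for which every such decomposition has $2^{\Omega(\ell)}$ bits.*

*Proof.* Take $X_0,\dots,X_{\ell-1}$ as above. Put $y_\ell=1$ and

$$Y_j=\begin{pmatrix}w_j&-y_j\\-y_j&y_{j+1}\end{pmatrix}\qquad(0\le j<\ell).$$

Require $X_j\succeq0$, $Y_j\succeq0$ and

$$\sum_j2^{\ell-j-1}\operatorname{tr}(X_jY_j)=t_\ell-2^{\ell-1}y_0+\sum_j2^{\ell-j-1}w_j\le0.$$

The last inequality is linear, and it forces $X_jY_j=0$ for all $j$. Hence

$$y_j=t_jy_{j+1},\qquad w_j=t_jy_j,\qquad (t_{j+1}-t_j^2)\,y_{j+1}=0.$$

All $t_j$ are positive, and therefore so are all $y_j$. The system thus has exactly one solution. It is rational, lies in the unit cube, and has $t_\ell=2^{-2^\ell}$.

The polynomial $f_\ell$ given by Theorem 1.1 has a single Gram matrix, which is rational. So $f_\ell$ is a sum of squares of rational polynomials. From any such decomposition one can compute this Gram matrix, and then the binary expansion of $2^{2^\ell}$, in time polynomial in $\ell$ and the length of the decomposition. ∎

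## 4. A Local Description of Nonnegative Polynomials

We now turn to Theorem 1.3. On a sufficiently small box, a polynomial of degree $r$ is very close to one of logarithmic degree. This is classical, and Moroz [Mor] used a related decomposition for fast root finding. The point for us is that, for fixed $n$, the number of boxes is proportional to the dimension of $\mathcal V_{n,r}$.

Let $\|p\|_1$ be the sum of the absolute values of the Chebyshev coefficients of $p$. We give each box affine coordinates $\tau\in[-1,1]^n$.

**Lemma 4.1.** *Let $r\ge1$. The cube $[-1,1]^n$ is covered by $(13r)^n$ explicit boxes with the following property. On each box $\mathcal C$, every $p\in\mathcal V_{n,r}$ has an expansion $p=\sum_\alpha a_\alpha\tau^\alpha$ with*

$$|a_\alpha|\le e\,\|p\|_1\,2^{-|\alpha|}.$$

*Hence the truncation $M_{\mathcal C}\,p$ to the terms with all $\alpha_i<k$ satisfies $|p-M_{\mathcal C}\,p|\le e\|p\|_1\,n\,2^{n-k}$ on $\mathcal C$.*

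*Proof.* Let $\delta=1/(8r)$. Choose $13r$ angles $\theta\in[0,\pi]$ such that every point of $[0,\pi]$ is within $\delta$ of one of them. The intervals with center $\cos\theta$ and half-length $h=\delta(\sin\theta+\delta)$ cover $[-1,1]$. Our boxes are the products of these intervals.

Write a complex number as $t=\cos(\varphi+iy)$ with $\varphi\in[0,\pi]$. We use the identity $|\sin(x+iy)|^2=\sin^2x+\sinh^2y$ and the concavity bound $\sin\frac{\varphi+\theta}2\ge\frac12\sin\theta$. They give

$$|t-\cos\theta|=2\Big|\sin\frac{\varphi+\theta+iy}2\Big|\,\Big|\sin\frac{\varphi-\theta+iy}2\Big|\ge\frac{|y|(\sin\theta+|y|)}4.$$

So $|t-\cos\theta|\le2h$ implies $|y|\le8\delta=1/r$. The Chebyshev polynomials then satisfy $|T_j(t)|\le e^{j/r}$.

It follows that $|p|\le e\|p\|_1$ on the complex polydisc $|\tau_i|\le2$. Cauchy's estimate gives the coefficient bound, and summing geometric series gives the truncation bound. ∎

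## 5. Optimization over Products of Small Convex Sets

Lemma 4.1 leads to many convex constraints of small dimension. We can test membership in these sets, but we have no closed-form barrier for them. This section shows that membership tests suffice.

The method adapts the robust path-following framework of Cohen, Lee and Song [CLS] and Lee, Song and Zhang [LSZ], with deterministic lazy updates in the style of [vdB, DLY]. Sampling was used to evaluate the entropic barrier in [BdK]. We give a full proof because we need blocks of growing dimension together with inexact barrier derivatives.

**Theorem 5.1.** *Let $K=\prod_iK_i\subset\mathbb R^N$, where each $K_i\subset\mathbb R^{\nu_i}$ is a convex body given by a membership oracle and $\nu_i\le\nu$. Suppose that each $K_i$ contains a known ball of radius $1/R$ and lies in the ball of radius $R\ge2$ about the origin. Let $A$ have full row rank, let the entries of $A,b,c$ be at most $R$ in absolute value, and assume that $\{x\in K:Ax=b\}$ is nonempty. Let $\mathrm{OPT}$ be the minimum of $c^Tx$ over this set.*

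*For $0<\varepsilon<1/2$, one can find, with probability at least $1-\varepsilon$, a point $x\in K$ with*

$$\|Ax-b\|_2\le\varepsilon,\qquad c^Tx\le\mathrm{OPT}+\varepsilon.$$

*The algorithm uses $N^{\omega_*+o(1)}\mathcal L$ operations and $N\mathcal L$ membership queries, where $\mathcal L=(\nu\log(NR/\varepsilon))^{O(1)}$.*

### 5.1. The entropic barrier

For $s\in\mathbb R^{\nu_i}$, let $\mu_i(s)$ and $C_i(s)$ be the mean and covariance of the density proportional to $e^{-s^Ty}$ on $K_i$. Write $\|v\|_C=(v^TCv)^{1/2}$.

The convex conjugate of the log-Laplace transform of $K_i$ is a $\nu_i$-self-concordant barrier for $K_i$ [BE, Che]. Its gradient at $\mu_i(s)$ is $-s$, and its Hessian there is $C_i(s)^{-1}$. The standard properties of such barriers and their conjugates [NN] give the following facts. Here $\mu=\mu_i(s)$, $C=C_i(s)$ and $\rho=\|\sigma\|_C\le1/2$.

- **(B1)** $(1-\rho)^2C\preceq C_i(s+\sigma)\preceq(1-\rho)^{-2}C$, and $\|\mu_i(s+\sigma)-\mu+C\sigma\|_{C^{-1}}\le2\rho^2$.
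- **(B2)** $\|s\|_C^2\le\nu_i$, and $s^T(\mu-y)\le\nu_i$ for all $y\in K_i$.
- **(B3)** $K_i$ contains the ellipsoid $\|y-\mu\|_{C^{-1}}<1$. For $s=0$, it lies in the ellipsoid $\|y-\mu\|_{C^{-1}}\le3\nu_i$.

We also use the standard algorithms for sampling and rounding log-concave densities [KV, LV].

- **(B4)** Given $s$ and $\delta,\eta\in(0,1/2)$, one can compute $\bar\mu$ and $\bar C$ such that, with probability at least $1-\eta$,
$$\|\bar\mu-\mu\|_{C^{-1}}\le\delta,\qquad e^{-\delta}C\preceq\bar C\preceq e^{\delta}C.$$
The numbers of operations and queries are polynomial in $\nu_i$, $1/\delta$, $\log(R(2+\|s\|))$ and $\log(1/\eta)$.

We choose $\eta$ so that all calls succeed with probability at least $1-\varepsilon$, and we assume from now on that they do.

### 5.2. Initialization

We will add one variable, and $N$ henceforth includes it. Set

$$\beta=10^{-3},\qquad\lambda=\frac{2\ln(8N)}\beta,\qquad\delta=\frac1{10\lambda},\qquad\theta=\frac{\beta\delta}{\sqrt N}.$$

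In particular, $\delta\le\beta/50$.

Use (B4) to find points $x_i^0$ within $\delta$ of $\mu_i(0)$ in the norm of $C_i(0)^{-1}$. By (B3), $C_i(0)\succeq(3\nu R)^{-2}I$, so $K_i$ contains the ball of radius $r_0=1/(6\nu R)$ about $x_i^0$.

Add a block $\xi\in[0,2]$ with cost $M\xi$, and replace the equations by

$$Ax+\xi(b-Ax^0)=b.$$

The point $(x^0,1)$ is feasible, and the new optimal value is at most $\mathrm{OPT}$. Any feasible point with objective value at most $\mathrm{OPT}+\varepsilon$ has $M\xi\le(NR)^{O(1)}$. For a suitable $M=(NR)^{O(1)}/\varepsilon$, it therefore satisfies the conclusions of Theorem 5.1. We reuse $A,b,c,x^0$ for the enlarged problem.

The algorithm maintains $(x,s,t)$ with

$$Ax=b,\qquad s-tc\in\operatorname{range}A^T.$$

For each block, put

$$C_i=C_i(s_i),\qquad e_i=x_i-\mu_i(s_i),\qquad\gamma_i=\|e_i\|_{C_i^{-1}}.$$

Our invariant is

$$\Phi:=\sum_ie^{\lambda\gamma_i}\le e^{\lambda\beta}=64N^2.\tag{5.1}$$

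Start with $x=x^0$, $t=t_0=\delta/(R\|c\|_2)$ and $s=t_0c$. Since $C_i(0)\preceq R^2I$, property (B1) gives $\gamma_i\le3\delta$. So (5.1) holds initially.

The invariant implies $\gamma_i\le\beta$. By (B2) and (B3), it follows that $x\in K$ and

$$s_i^T(x_i-y)\le2\nu_i\qquad\text{for all }y\in K_i.\tag{5.2}$$

Summing (5.2) at an optimal point shows that $c^Tx$ exceeds the optimal value by at most $2N/t$. Each iteration multiplies $t$ by $1+\theta$, and we stop once $t\ge2N/\varepsilon$. The number of iterations is thus $T\le\sqrt N\,\mathcal L$.

Taking $y=x_i^0-r_0s_i/\|s_i\|_2$ in (5.2) and summing gives

$$r_0\sum_i\|s_i\|_2\le2N+t\,c^T(x^0-x).$$

Hence $\log(2+\|s_i\|_2)=O(\log(NR/\varepsilon))$ throughout. Every call to (B4) with accuracy of order $\delta$ therefore costs $\mathcal L$.

### 5.3. The iteration

We store approximations $\bar C_i$ and $\bar e_i$ that satisfy

$$e^{-\delta}C_i\preceq\bar C_i\preceq e^\delta C_i,\qquad\|\bar e_i-e_i\|_{C_i^{-1}}\le\delta.\tag{5.3}$$

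Section 5.4 explains how they are maintained. Let $\bar C$ be the block diagonal matrix with blocks $\bar C_i$, and let $\bar\gamma_i=\|\bar e_i\|_{\bar C_i^{-1}}$. Then $|\bar\gamma_i-\gamma_i|\le2\delta$.

Call block $i$ *active* if $\bar\gamma_i\ge\beta/2$. For an active block, put $\bar w_i=e^{\lambda\bar\gamma_i}$ and $g_i=\bar w_i\bar e_i/\bar\gamma_i$. For the other blocks, put $\bar w_i=0$ and $g_i=0$. Let $h=-\delta g/\|\bar w\|_2$, or $h=0$ if no block is active.

One iteration computes

$$\Delta s=A^T(A\bar CA^T)^{-1}Ah,\qquad\Delta x=h-\bar C\Delta s,$$

and updates

$$x^+=x+\Delta x,\qquad s^+=(1+\theta)s+\Delta s,\qquad t^+=(1+\theta)t.$$

This preserves the linear conditions. Since $\Delta x^T\Delta s=0$, we have

$$\|\Delta x\|_{\bar C^{-1}}^2+\|\Delta s\|_{\bar C}^2=\|h\|^2_{\bar C^{-1}}\le\delta^2.$$

Define the *movement* of block $i$ as

$$\ell_i=1.1\big(\|\Delta x_i\|_{\bar C_i^{-1}}+\|\Delta s_i\|_{\bar C_i}\big)+\theta\sqrt{\nu_i}.$$

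By (5.3) and (B2),

$$\|\Delta x_i\|_{C_i^{-1}}+\|\Delta s_i\|_{C_i}+\theta\|s_i\|_{C_i}\le\ell_i,\qquad\|\ell\|_2\le2\delta.\tag{5.4}$$

**Lemma 5.2.** *If (5.1) and (5.3) hold before an iteration, then (5.1) holds after it.*

*Proof.* For an active block, $h_i=-\kappa_i\bar e_i$ with $\kappa_i=\delta\bar w_i/(\bar\gamma_i\|\bar w\|_2)\le1$. Therefore

$$\|e_i+h_i\|_{C_i^{-1}}\le(1-\kappa_i)\gamma_i+\kappa_i\delta\le\gamma_i-u_i,\qquad u_i:=\frac{\delta\bar w_i}{2\|\bar w\|_2},$$

where we used $\gamma_i-\delta\ge\bar\gamma_i/2$. The resulting bound also holds for inactive blocks, with $u_i=0$.

By (B1),

$$e_i^+=e_i+h_i+(C_i-\bar C_i)\Delta s_i+\theta C_is_i+r_i,\qquad\|r_i\|_{C_i^{-1}}\le2\ell_i^2.$$

Consequently,

$$\|e_i^+\|_{C_i^{-1}}\le\gamma_i-u_i+\theta\sqrt{\nu_i}+\beta\ell_i\le2\beta.$$

Passing to the norm at $s_i^+$ multiplies this by at most $1+2\ell_i$. Hence

$$\gamma_i^+\le\gamma_i-u_i+v_i,\qquad v_i:=\theta\sqrt{\nu_i}+5\beta\ell_i,\qquad\|v\|_2\le11\beta\delta.$$

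Let $w_i=e^{\lambda\gamma_i}$. For $0\le u,v\le1$ we have $e^{v-u}\le1-u/2+2v$, so

$$\Phi^+\le\Phi-\frac\lambda2\sum_iw_iu_i+2\lambda\sum_iw_iv_i.\tag{5.5}$$

If $\Phi\le32N^2$, then (5.5) gives $\Phi^+\le2\Phi\le64N^2$.

Suppose instead that $\Phi>32N^2$. Each inactive block has $w_i\le16N$, so the active blocks contribute at least $16N^2$ to $\Phi$. It follows that

$$\|w_{\rm active}\|_2\ge16N^{3/2}\ge\|w_{\rm inactive}\|_2.$$

On active blocks, $w_i$ and $\bar w_i$ agree within a factor $e^{0.2}$. Thus

$$\sum_iw_iu_i\ge\frac\delta3\|w_{\rm active}\|_2\ge\frac\delta6\|w\|_2.$$

Now (5.5) yields $\Phi^+\le\Phi-\lambda\delta\|w\|_2\,(1/12-22\beta)\le\Phi$. ∎

### 5.4. Complexity of the iterations

To *refresh* a block, we apply (B4) with accuracy $\delta/4$ and set $\bar e_i=x_i-\bar\mu$. We refresh all blocks initially. Let

$$\zeta=\frac{\delta}{40(1+\log_2T)}.$$

After iteration $j$, and for every $q$ with $2^q\mid j$, we refresh each block whose total movement in the last $2^q$ iterations is at least $\zeta$.

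**Lemma 5.3.** *This rule maintains (5.3). Each application of it with a given $q$ selects $O(4^q\log^2T)$ blocks.*

*Proof.* The iterations since the last refresh of a block form a union of at most $2(1+\log_2T)$ dyadic intervals. The block moved by less than $\zeta$ in each of them, so its total movement is at most $\delta/20$.

By (B1) and (5.4), one iteration changes $C_i$ by a factor of at most $e^{3\ell_i}$, and changes $e_i$ by at most $2\ell_i$ in the current norm. Combined with the accuracy $\delta/4$ of the refresh, this gives (5.3).

The vector of total movements over $2^q$ iterations has norm at most $2^{q+1}\delta$. So at most $(2^{q+1}\delta/\zeta)^2$ of its entries reach $\zeta$. ∎

*Proof of Theorem 5.1.* Correctness follows from Lemmas 5.2 and 5.3 by induction. The number of refreshes is at most

$$N+\sum_q\frac T{2^q}\min\{N,\,O(4^q\log^2T)\}\le N\mathcal L.$$

This gives the bound on queries and on the cost of sampling.

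It remains to compute $Pg$ in each iteration, where $P=A^T(A\bar CA^T)^{-1}A$. Both $g$ and $\bar C$ change only on refreshed blocks. Fix $a\in[0,1]$ attaining $\omega_*$, and choose $q_0$ with $4^{q_0}=\Theta(N^a)$.

Every $2^{q_0}$ iterations we make a *checkpoint*, at which we store the current values $\bar C_0$, $g_0$, $P_0$ and $P_0g_0$. The initial checkpoint costs $N^{\omega+o(1)}$ operations.

Let $E$ be the matrix that selects the coordinates refreshed since the last checkpoint, and write $\bar C=\bar C_0+EDE^T$. The Woodbury identity gives

$$P=P_0-P_0E\,(I+DE^TP_0E)^{-1}DE^TP_0.\tag{5.6}$$

Between checkpoints, $E$ has at most $N^a\mathcal L$ columns by Lemma 5.3. Also, $P_0g=P_0g_0+P_0EE^T(g-g_0)$. Thus (5.6) yields $Pg$ in $(N^{1+a}+N^{a\omega+o(1)})\mathcal L$ operations. The rest of an iteration costs $N\mathcal L$. Over all iterations, these costs have exponents $3/2+a$ and $1/2+a\omega$.

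Consider a checkpoint at an iteration whose index is divisible by $2^q$ but not by $2^{q+1}$, where $q\ge q_0$. There $E$ has at most $\min\{N,4^q\mathcal L\}$ columns, and we evaluate (5.6) as a matrix. There are at most $T/2^q$ such checkpoints.

If $4^q=N^\rho$ with $\rho\le1$, their total cost has exponent $\omega(\rho)+(1-\rho)/2$. By convexity, this is largest at $\rho=a$ or $\rho=1$. Larger values of $q$ contribute exponent at most $\omega$. All these exponents are at most $\omega_*$. ∎

## 6. Optimization over Nonnegative Polynomials

*Proof of Theorem 1.3.* We may assume $r\ge1$. Put $\eta=\varepsilon/(5NR)$, and choose $k=O(n+\log(NR/\varepsilon))$ so that

$$e\,NR\,n\,2^{n-k}\le\eta.$$

Let $\nu=k^n$. For each $j$ and each box $\mathcal C$ of Lemma 4.1, define $K_{j,\mathcal C}\subset\mathbb R^\nu$ as the set of polynomials in the local coordinates of $\mathcal C$ that

- have degree less than $k$ in each variable,
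- have coefficients of absolute value at most $3NR$, and
- are nonnegative on $\mathcal S_j\cap\mathcal C$.

This set is compact and convex. It contains the ball of radius $3NR/(2\nu)$ about the constant polynomial $3NR/2$.

Testing membership in $K_{j,\mathcal C}$ means deciding whether $m+O(n)$ polynomial inequalities of degree at most $\max\{d_0,nk\}$ in $n$ variables have a common solution. This takes $(n\,m\,d_0\,k)^{O(n)}$ arithmetic operations and comparisons [Ren].

Write $x=(p_1,\dots,p_J)$. We minimize $c^Tx$ subject to

$$x\in[-R,R]^N,\qquad\|w\|_\infty\le\eta,\qquad a_{j,\mathcal C}\in K_{j,\mathcal C},$$

$$Ax-w=b,\qquad a_{j,\mathcal C}-M_{\mathcal C}\,p_j=\eta\quad\text{for all }j,\mathcal C.$$

In the last equation, $\eta$ denotes a constant polynomial. Each coordinate of $x$ and of $w$ is treated as a block of dimension one. The equations have full row rank, since each contains its own coordinate of $w$ or of some $a_{j,\mathcal C}$.

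Because $\dim\mathcal V_{n,r}\ge(r/n)^n$, the total dimension is $O(N(13nk)^n)$. The matrices $M_{\mathcal C}$ are computed from the Chebyshev recurrence within the stated operation bound.

By Lemma 4.1, the bounded optimal solution of (1.1) extends to a feasible point of this problem. So the optimal value of this problem is at most $\mathrm{OPT}$.

Apply Theorem 5.1 with accuracy $\eta/\nu$. The residual of each local equation is then a polynomial bounded by $\eta$ on its box. Hence, on $\mathcal S_j\cap\mathcal C$, the returned polynomials satisfy

$$p_j\ge M_{\mathcal C}\,p_j-\eta\ge a_{j,\mathcal C}-3\eta\ge-3\eta.$$

Therefore $\hat x=(p_1+3\eta,\dots,p_J+3\eta)$ belongs to $\mathcal K$. Moreover,

$$\|A\hat x-b\|_\infty\le2\eta+3\eta JR\le\varepsilon,\qquad c^T\hat x\le\mathrm{OPT}+\eta+3\eta JR\le\mathrm{OPT}+\varepsilon.$$

The operation count follows from Theorem 5.1. ∎

## 7. Conclusions

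Sums of squares are usually viewed as the tractable substitute for nonnegativity. With a fixed number of variables and high degree, our results point the other way. A single bivariate polynomial can encode an arbitrary semidefinite feasibility problem in its Gram matrices. Nonnegativity, in contrast, is a local property, and optimizing over it costs about as much as solving a dense linear program.

The results have limits. Theorem 1.2 concerns exact decisions, and SOS programs can still be solved approximately in polynomial time. Theorem 1.3 is an asymptotic bound in real arithmetic. Its factor $\log^{O(n)}(NR/\varepsilon)$ is large, it produces no SOS certificates, and we make no claim about its practical speed. We leave open whether optimization over the SOS cone of a prescribed degree can be done with the same exponent.
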